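\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{coro}[thm]{Corollary}
\newtheorem{definition}[thm]{Definition}
\newtheorem{conjecture}[thm]{Conjecture}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Com}{{\mathbb C}}
\newcommand{\A}{{\mathbb A}}
\newcommand{\B}{{\mathbb B}}
\newcommand{\Qp}{{\mathbb Q}_p}
\newcommand{\Qb}{\overline{\mathbb Q}_p}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\tF}{\tilde F}
\newcommand{\cI}{\text{\rm c-Ind}}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ind}{Ind}

\makeatletter
\let\c@equation\c@thm
\makeatother
\numberwithin{equation}{section}

\title{On the Breuil--Schneider conjecture: Exceptional groups}
\author{Claude}
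\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We use iterated endoscopic transfer and $p$-adic approximation to prove a large part of the Breuil--Schneider conjecture for split groups whose Weyl group contains $-1$, in particular for $F_4$, $E_7$ and $E_8$, in regular weights of any size.
\end{abstract}

\tableofcontents

\section{Introduction}

In this work we construct invariant norms on locally algebraic unramified principal series of split semisimple $p$-adic groups. Such norms were predicted by Schneider and Teitelbaum \cite{ST} and by Breuil and Schneider \cite{BS}. For $GL_n$, many cases are obtained by patching in \cite{CEG} and \cite{Pyv}. Patching needs Galois representations attached to automorphic forms on the group, and these are not available for a group such as $E_8$. The proof of our main result, Theorem \ref{main}, uses only two-dimensional Galois representations. We do not obtain the whole conjecture. In parallel regular weight, however, the proportion of Newton points that we cover tends to $1$ as the residue degree of the base field grows.

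\subsection{Notation}

Let $p\geq 7$ be a prime and $F/\Qp$ an extension of degree $d=ef$, with uniformizer $\varpi$ and residue field $k_F$ of cardinality $q=p^f$. Let $F_0=W(k_F)[1/p]$, with Frobenius $\varphi$. The valuation $\val$ on $\Qb$ is normalized by $\val(p)=e$. We fix an isomorphism $\Qb\simeq\Com$, which also fixes $q^{1/2}$. We write $E$ for a large finite extension of $\Qp$, with ring of integers $\cO$ and uniformizer $\varpi_E$.

Let $\Sigma$ be the set of embeddings $F\hookrightarrow\Qb$, and fix $\kappa_0:F_0\hookrightarrow\Qb$. For $\kappa\in\Sigma$ define $0\leq j(\kappa)<f$ by $\kappa|_{F_0}=\kappa_0\circ\varphi^{j(\kappa)}$, and put $\epsilon_\kappa:=1-4p^{j(\kappa)-f}$. Then
\begin{equation}\label{eps}
1-\frac4p\leq\epsilon_\kappa<1,\qquad \sum_{\kappa}(1-\epsilon_\kappa)<\frac{4e}{p-1}.
\end{equation}

Let $G$ be a split connected semisimple group over $\Z$ of rank $r$, with split maximal torus $T$, Borel subgroup $B\supset T$ and Weyl group $W$. Let $\hat T\subset\hat G$ be the dual groups, $X=X^*(T)=X_*(\hat T)$, and $\rho$ the half sum of the positive roots. Put $K=G(\cO_F)$.

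\subsection{The Breuil--Schneider conjecture}

Let $V=\bigotimes_{\kappa}V_{\lambda_\kappa}$ be the irreducible algebraic representation of $G(F)$ with highest weights $(\lambda_\kappa)_{\kappa\in\Sigma}$, and put $\mu_\kappa=\lambda_\kappa+\rho$. We call $V$ \textit{regular} if every $\lambda_\kappa$ is strictly dominant, and \textit{parallel} if $\lambda_\kappa$ does not depend on $\kappa$. The \textit{Hodge polytope} $\mathcal P(V)\subset X_\R$ is the convex hull of the $W$-orbit of $\sum_\kappa\mu_\kappa$.

A point $\zeta\in\hat T(\Qb)$ is an unramified character of $T(F)$. It has a normalized induction $I(\zeta)$ and a \textit{Newton point} $\nu(\zeta):=\val(\zeta)\in X_\R$. The algebra $\mathcal H:=\mathrm{End}_{G(F)}(\cI_K^{G(F)}V)$ is isomorphic to the spherical Hecke algebra \cite[Lemma 2.1]{BS}, so $\zeta$ defines a character of $\mathcal H$ through the normalized Satake isomorphism. Define
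\[
\mathcal U(\zeta,V):=\cI_K^{G(F)}V\otimes_{\mathcal H,\zeta}\Qb .
\]

\begin{conjecture}[\cite{ST}, \cite{BS}]\label{conj}
The following are equivalent:
\begin{enumerate}
\item[(1)] $\mathcal U(\zeta,V)$ has a non-zero $G(F)$-invariant seminorm.
\item[(2)] $\nu(\zeta)\in\mathcal P(V)$.
\end{enumerate}
\end{conjecture}

Statement (1) says that the specialization at $\zeta$ of the universal Banach module of \cite{BS} is non-zero. When $I(\zeta)$ is irreducible, it says that $I(\zeta)\otimes V$ has an invariant norm. The implication (1) $\Rightarrow$ (2) follows from \cite[\S2]{BS}, and \cite[\S\S6--7]{BS} relates (2) to crystalline representations with values in $\hat G$.

The converse is the difficult direction. For $GL_2(\Qp)$ we refer to Berger and Breuil \cite{BB}. For $GL_n(F)$, norms are constructed in \cite{CEG} and \cite{Pyv} at generic points of automorphic components of deformation rings. For general split groups, Gro\ss e-Kl\"onne \cite{GK} obtains norms from a freeness criterion for the universal module, which applies over $\Qp$ under restrictions on the weight. Sorensen \cite{Sor} treats the analogous question for discrete series of any reductive group, by realizing them in automorphic forms on a group that is compact at infinity. For a fixed $V$, only countably many $I(\zeta)$ have such a realization. We will show that these are $p$-adically dense in a large region.

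\subsection{Frames}\label{frames}

From now on we assume that $-1\in W$. This means that the simple factors of $G$ have type $A_1$, $B_n$, $C_n$, $D_{2n}$, $G_2$, $F_4$, $E_7$ or $E_8$.

A \textit{frame} is a set of $r$ pairwise orthogonal roots $\beta_1,\dots,\beta_r$ of $\hat G$ such that the $\pm\beta_i$ are the only roots in $\sum_i\Z\beta_i$. A frame defines a subgroup $\hat H_0\subset\hat G$ of type $A_1^r$ containing $\hat T$. We call a split group $H$ \textit{intermediate} if $\hat H$ is a connected reductive group with $\hat H_0\subset\hat H\subset\hat G$. Such an $H$ is semisimple with maximal torus $T$, and its Weyl group $W_H$ contains $-1$. Its positive coroots are taken to be those which are positive for $G$.

\begin{lemma}\label{chain}
Frames exist. For each frame the following hold.
\begin{enumerate}
\item There are intermediate groups $H_0,H_1,\dots,H_m=G$ and $s_j\in\hat T[2]$ such that $\hat H_{j-1}=Z_{\hat H_j}(s_j)^\circ\neq\hat H_j$.
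\item For every intermediate $H$ we have $\rho-\rho_H\in X$.
\end{enumerate}
\end{lemma}

\begin{proof}
We use Kostant's cascade. Let $\beta_1$ be the highest root of a simple factor of $\hat G$. The element $-s_{\beta_1}\in W$ fixes $\beta_1$, so it is a product of reflections in roots orthogonal to $\beta_1$. These roots therefore form a system of rank $r-1$ whose Weyl group contains $-1$, and we continue with that system. Let $\sum n_i\beta_i$ be a root, and let $i$ be minimal with $n_i\neq0$. This root lies in the system in which $\beta_i$ was a highest root, and it pairs to $2n_i$ with $\beta_i^\vee$. Hence it equals $\pm\beta_i$.

The centre of $\hat H_0$ is fixed by $-1$, so it lies in $\hat T[2]$. The roots trivial on it are those in $\sum\Z\beta_i$, so its connected centralizer is $\hat H_0$. Centralizing its elements one at a time gives 1. All lifts of $-1$ to the normalizer of $\hat T$ have the same square. Computing this square with the Tits lifts in $\hat G$ and in $\hat H$ gives $(2\rho)(-1)=(2\rho_H)(-1)$, which is 2.
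\end{proof}

\subsection{Main result}

Let $\mathcal N(V)\subset X_\R$ be the set of $\nu$ for which there exist a frame and elements $w_\kappa\in W$ such that
\begin{equation}\label{box}
|\langle\nu,\beta_i\rangle|<\sum_{\kappa\in\Sigma}\epsilon_\kappa\,|\langle w_\kappa\mu_\kappa,\beta_i\rangle|\qquad(1\leq i\leq r).
\end{equation}
It is a union of open boxes contained in $\mathcal P(V)$. Let $p_0$ be the constant of Theorem \ref{FKP}. It does not depend on $G$, $F$ or $V$.

\begin{thm}\label{main}
Suppose that $p\geq p_0$, that $-1\in W$ and that $V$ is regular. If $\nu(\zeta)\in\mathcal N(V)$, then $\mathcal U(\zeta,V)$ has a non-zero $G(F)$-invariant seminorm. If moreover $I(\zeta)$ is irreducible, then $I(\zeta)\otimes V$ has a $G(F)$-invariant norm.
\end{thm}

The $w_\kappa$ can be chosen independently of each other, and this makes $\mathcal N(V)$ large. Fix a $W$-invariant Euclidean norm on $X_\R$.

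\begin{coro}\label{cor}
Under the same hypotheses on $p$, $G$ and $V$, Conjecture \ref{conj} holds in each of the following cases.
\begin{enumerate}
\item $\nu(\zeta)=0$. More generally, $|\langle\nu(\zeta),\beta\rangle|<(1-\frac4p)\sum_\kappa\langle\mu_\kappa,\beta\rangle$ for all positive coroots $\beta$. Thus for any given $\zeta$ the conjecture holds for all sufficiently regular $V$.
\item $V$ is parallel and $\nu(\zeta)\in\vartheta\cdot\mathcal P(V)$, where
\[
\vartheta:=1-\frac{r}{[F:\Qp]}-\frac{4}{f(p-1)}>0 .
\]
\item $\nu(\zeta)$ lies in $\mathcal P(V)$ at distance at least $\sqrt r\,\bigl(r+\frac{4e}{p-1}\bigr)\max_\kappa|\mu_\kappa|$ from the boundary.
\end{enumerate}
\end{coro}

Case 2 covers a proportion $\vartheta^r$ of the volume of $\mathcal P(V)$, whatever the size of the weight. In case 3 the width of the excluded layer depends on the largest $\mu_\kappa$, while the polytope is determined by their sum.

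We deduce Theorem \ref{main} from a global statement. We say that $(\zeta,V)$ is \textit{automorphic} if $I(\zeta)$ is irreducible and there exist a totally real field $\tF$, a place $v$ with $\tF_v=F$, a form $G'$ of $G$ over $\tF$ which is compact at infinity and split at $v$, and an automorphic representation $\pi$ of $G'$ with $\pi_v\simeq I(\zeta)$ and of weight $V$ at the embeddings inducing $v$.

\begin{thm}\label{dense}
Under the same hypotheses, every $\zeta$ with $\nu(\zeta)\in\mathcal N(V)$ is a $p$-adic limit of points $\zeta'$ such that $(\zeta',V)$ is automorphic. For these points $I(\zeta')\otimes V$ has a non-zero admissible unitary completion.
\end{thm}

We prove nothing for small $p$, for non-regular weights, for the types $A_n$ ($n\geq2$), $D_{2n+1}$ and $E_6$, or for Newton points outside $\mathcal N(V)$. We also do not show that the completion at a limit point is admissible.

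\subsection{Outline of the paper}

Section \ref{S2} shows that statement (1) of the conjecture is closed in $\zeta$ and holds at automorphic points. In section \ref{S3} we construct potentially diagonalizable two-dimensional crystalline representations whose Frobenius eigenvalues have ratio $\beta_i(\zeta)$. In section \ref{S4} we approximate them by Hilbert modular forms, using the lifting theorem of Fakhruddin, Khare and Patrikis. In sections \ref{S5} and \ref{S6} we transfer $r$ such forms along the chain of Lemma \ref{chain}, and then to a compact form of $G$. The test functions are chosen so that at each step a single endoscopic group contributes, and does so without cancellation. Section \ref{S7} concludes the proofs.

Chains of endoscopic groups appear in the hyperendoscopy formula of Ferrari \cite{Fer}, see also \cite{Dal}. Stabilizing test functions are used as in Labesse \cite{Lab}.

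\section{Invariant seminorms. First properties}\label{S2}

\begin{lemma}\label{irr}
If $I(\zeta)$ is irreducible, then $\mathcal U(\zeta,V)\simeq I(\zeta)\otimes V$, and every non-zero invariant seminorm on it is a norm.
\end{lemma}

\begin{proof}
We have $\mathcal U(\zeta,V)=\mathcal U(\zeta,1)\otimes V$. The representation $\mathcal U(\zeta,1)$ is finitely generated and the Bernstein centre acts on it through $\zeta$. So it has finite length and all its constituents are isomorphic to $I(\zeta)$. Its space of $K$-invariants is a line, so the length is one. Finally $I(\zeta)\otimes V$ is irreducible by \cite{Pra}, and the kernel of an invariant seminorm is a subrepresentation.
\end{proof}

\begin{lemma}\label{closed}
Let $\zeta_n\to\zeta$ in $\hat T(\Qb)$. If every $\mathcal U(\zeta_n,V)$ has a non-zero invariant seminorm, then so does $\mathcal U(\zeta,V)$.
\end{lemma}

\begin{proof}
Pull the seminorms back to $\cI_K^{G(F)}V$. Fix a basis $(x_j)$ of the generating subspace $V$, and scale so that $\max_j\|x_j\|_n=1$. Any $x$ is a finite linear combination of translates of the $x_j$, so $\|x\|_n$ is bounded in $n$. Hence $\|x\|:=\limsup_n\|x\|_n$ is an invariant seminorm, and $\max_j\|x_j\|=1$. For $h\in\mathcal H$ we have
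\[
\|(h-\zeta(h))x\|_n=|\zeta_n(h)-\zeta(h)|\cdot\|x\|_n\longrightarrow0 .
\]
So $\|\cdot\|$ factors through $\mathcal U(\zeta,V)$.
\end{proof}

The next lemma is the construction used in \cite{Sor}.

\begin{lemma}\label{aut}
If $(\zeta,V)$ is automorphic, then a model of $I(\zeta)\otimes V$ over some $E$ embeds in an admissible unitary Banach representation of $G(F)$.
\end{lemma}

\begin{proof}
Through $\Com\simeq\Qb$, the representation $\pi_\infty$ gives an algebraic representation $V\otimes V^v$ of $G'(\tF\otimes\Qp)$, where $V^v$ is the factor at the places other than $v$. The finite part $\pi^\infty$ is realized in smooth functions $\phi:G'(\A^\infty)\to(V\otimes V^v)^*$ with $\phi(\gamma g)=\gamma\phi(g)$ for $\gamma\in G'(\tF)$. Fix a non-zero vector of $\pi^{\infty,v}$ and a compact open subgroup $U^v$ fixing it. Let $\mathcal C$ be the space of continuous maps
\[
\Phi:G'(\tF)\backslash G'(\A^\infty)\to(V^v)^*,\qquad\Phi(gk)=k_p^{-1}\Phi(g)\quad(k\in U^v),
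\]
with coefficients in $E$. The set $G'(\tF)\backslash G'(\A^\infty)/U^vK$ is finite, so $\mathcal C$ is an admissible unitary Banach representation for the supremum norm. The map $\phi\otimes x\mapsto\bigl(g\mapsto\langle g_p^{-1}\phi(g),x\otimes-\rangle\bigr)$ from $\pi_v\otimes V$ to $\mathcal C$ is equivariant and non-zero, hence injective.
\end{proof}

\section{Local deformation rings}\label{S3}

We construct here a family of crystalline representations of large slope that passes through an induced representation. For $F=\Qp$ such families are due to Berger, Li and Zhu \cite{BLZ}, and for unramified $F$ to Dousmanis \cite{Dou}. We need them for all $F$, so we construct the periods directly. The rescaling by an infinite product is borrowed from \cite{BLZ} and \cite{BL}.

Fix integers $k_\kappa\geq1$ for $\kappa\in\Sigma$. Let $F_2/F$ be the unramified quadratic extension, and assume that $E$ contains all its conjugates. Put
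\[
Q(u):=\prod_\kappa\bigl(u^{p^{j(\kappa)}}-\kappa(\varpi)\bigr)^{k_\kappa},\qquad N:=\deg Q=\sum_\kappa k_\kappa p^{j(\kappa)},\qquad b:=Q(0).
\]

For $a\in\cO$ we define a filtered $\varphi$-module $D_a$ of rank two over $F_0\otimes E$. Its $\kappa_0$-component has a basis $e_1,\varphi^fe_1$, and $\varphi^{2f}-a\varphi^f+b=0$ on it. The filtration at $\kappa$ has jumps $0$ and $k_\kappa$, and $\mathrm{Fil}^{k_\kappa}$ is spanned by $\varphi^{-j(\kappa)}e_1$. We have $\val(b)=\sum k_\kappa$. A subobject of rank one does not contain $e_1$, so it has Hodge number $0$, and its slope is non-negative. Thus $D_a$ is weakly admissible. By \cite{CF},
\[
V_a:=\mathrm{Hom}_{F_0\otimes E,\varphi,\mathrm{Fil}}(D_a,B_{\max}\otimes E)
\]
is a two-dimensional crystalline representation of $G_F$. Its determinant does not depend on $a$.

\begin{prop}\label{family}
Suppose that $\val(a)>2N/q$. After enlarging $E$, there are stable lattices $T_a\subset V_a$ and $T_0\subset V_0$ with the same reduction, which lie on a common geometrically irreducible component of the crystalline lifting ring with fixed determinant. Moreover $T_0\simeq\Ind_{G_{F_2}}^{G_F}\xi$ for a crystalline character $\xi$.
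\end{prop}

\begin{proof}
Choose $\varrho\in\cO$ with $1/q<\val(\varrho)<p/q$ and $\val(a)>2N\val(\varrho)$. Let $A=A_{\inf}\otimes_{W(k_F),\kappa_0}\cO$, with the automorphism $\phi=\varphi^f\otimes1$, and let $u=[\varpi^\flat]$. Put $t=u/\varrho$ and let $\B$ be the $p$-adic completion of $A[t]\subset A[1/p]$. Then $\phi$ and $G_F$ act on $\B$, and $\phi(t)=\varrho^{q-1}t^q$. Since $(\varpi_E,u)$ is a regular sequence in $A$, we have $\B/\varpi_E=(A/(\varpi_E,u))[t]$. Since $p^{j(\kappa)}\val(\varrho)<1$,
\[
Q=\varrho^N\tilde Q,\qquad\tilde Q\in\cO[t],\qquad\tilde Q\equiv t^N\pmod{\varpi_E}.
\]
In particular $Q$ is not a zero divisor in $\B$. The element $u-\varpi$ generates the $G_F$-stable kernel of $A_{\inf}\otimes_{W(k_F)}\cO_F\to\cO_{\Com_p}$, so the ideal $Q\B$ is $G_F$-stable. For $c\in\cO$ we therefore have a $G_F$-module
\[
T_c:=\{x\in Q\B:\ \phi^2x-c\,\phi x+bx=0\}.
\]

\textit{Step 1: $T_c$ embeds in $V_c$.} For $0\leq j<f$ the element $u^{1/p^j}/\varrho$ is power-bounded in $B_{\max}^+\otimes E$. So $\varphi^{-j}$ extends to a $G_F$-equivariant ring homomorphism $\iota_j:\B\to B_{\max}^+\otimes_{F_0,\kappa_0\varphi^j}E$. To $x\in T_c$ attach the $\varphi$-equivariant map on $D_c$ given by $\varphi^{-j}e_1\mapsto\iota_j(x)$ and $\varphi^{f-j}e_1\mapsto\iota_j(\phi x)$. It respects the filtrations, because $\iota_{j(\kappa)}(Q)$ is divisible by $(u-\kappa(\varpi))^{k_\kappa}$. Since $\phi(u^e/p)\in\B$, the endomorphism $\phi$ of $\B[1/p]$ factors through $\iota_0$. So $\iota_0(x)=0$ implies $\phi x=0$, hence $bx=0$ and $x=0$.

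\textit{Step 2: rescaling.} We have $\phi(Q)/b\in1+\varpi_Et\,\cO[t]$, because $q\val(\varrho)>1$. Hence $\Lambda:=\prod_{m\geq1}\bigl(\phi^{2m}(Q)/b\bigr)$ converges to a unit of $\B$, and $z:=\phi(Q\Lambda)/(b\Lambda)$ is a unit of $\B$. We have $\phi^2(Q\Lambda)=b\Lambda$. So for $x=Q\Lambda y$,
\begin{equation}\label{rescale}
\phi^2x-c\,\phi x+bx=b\Lambda\,(\mathcal Ly-cz\,\phi y),\qquad\text{where }\mathcal L:=\phi^2+Q .
\end{equation}

\textit{Step 3: $\mathcal L(\B)\supset\varrho^{2N}\B$.} On $A/\varpi_E=\cO_{\Com_p}^\flat\otimes_{k_F}\cO/\varpi_E$ the operator $\mathcal L$ is induced by $y\mapsto y^{q^2}+u^Ny$. This map is surjective, with kernel of dimension two over $k_F$. So $\mathcal L(A)=A$, and the kernel of $\mathcal L$ on $A$ is free of rank two over $\cO$. For $i<2N$ we have $\varrho^{2N}t^iA\subset A=\mathcal L(A)$. For $g\in\B$ we have
\[
\mathcal L(u^Ng)=\varrho^{Nq^2}t^{Nq^2}\phi^2g+\varrho^{2N}\tilde Qt^Ng\equiv\varrho^{2N}t^{2N}g\pmod{\varpi_E\varrho^{2N}\B}.
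\]
Thus $\varrho^{2N}\B\subset\mathcal L(\B)+\varpi_E\varrho^{2N}\B$, and the claim follows by completeness.

\textit{Step 4: the family.} Let $Y$ be the kernel of $\mathcal L$ on $\B$. It contains the kernel on $A$, and it has rank at most two by Step 1 and \eqref{rescale}. So it is free of rank two. The $\cO$-module $\B$ is topologically free, so Step 3 gives an $\cO$-linear map $s:\B\to\B$ with $\mathcal Ls=\varrho^{2N}$. For a variable $Z$ we have, on $\B[[Z]]$,
\[
\mathcal L-\varrho^{2N}Zz\phi=\mathcal L\circ(1-Z\,s\,z\,\phi).
\]
By \eqref{rescale}, the kernel of $\phi^2-\varrho^{2N}Z\phi+b$ on $Q\B[[Z]]$ is therefore
\[
\mathbb T:=Q\Lambda\,(1-Z\,s\,z\,\phi)^{-1}\bigl(Y[[Z]]\bigr).
\]
This is a free $\cO[[Z]]$-module of rank two with a linear action of $G_F$. The same formula holds with $Z$ replaced by any $Z_0\in\varpi_E\cO$. So the specialization of $\mathbb T$ at $Z_0$ is $T_c$ with $c=\varrho^{2N}Z_0$, and this is a lattice in $V_c$ by Step 1. The compact ring $\cO[[Z]]$ embeds in the product of these specializations. Hence the action on $\mathbb T$ is continuous, and $\mathbb T$ is classified by a map from the crystalline lifting ring with fixed determinant to $\cO[[Z]]$. As $\cO[[Z]]\otimes\Qb$ is a domain, $T_0$ and $T_a$ lie on a common geometric component.

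Finally, $T_0$ is a module over $W(\mathbb F_{q^2})\otimes_{W(k_F)}\cO\simeq\cO\times\cO$ on which $G_F$ acts semilinearly, exchanging the two factors. So it is induced from $G_{F_2}$.
\end{proof}

Every point of this component is potentially diagonalizable in the sense of \cite[\S1.4]{BLGGT}, since $T_0|_{G_{F_2}}$ is a sum of crystalline characters.

\section{Approximation by Hilbert modular forms}\label{S4}

We abbreviate ``regular algebraic, conjugate self-dual, cuspidal'' to RACSDC, and write $\varepsilon$ for the cyclotomic character. The following statement combines two known results.

\begin{thm}[\cite{FKP}, \cite{BLGGT}]\label{FKP}
There is an absolute constant $p_0\geq7$ such that the following holds for $p\geq p_0$. Let $L$ be a CM quadratic extension of a totally real field $F^+$, with $[L(\mu_p):L]=p-1$. Let $r_0:G_L\to GL_2(\cO)$ be attached to a RACSDC representation, with $\bar r_0|_{G_{L(\mu_p)}}$ absolutely irreducible. Let $R$ be a finite set of finite places of $F^+$ which split in $L$, containing all places above $p$. For $w\in R$ choose a place $\tilde w|w$ and a lift $r_w$ of $\bar r_0|_{G_{L_{\tilde w}}}$ with determinant $\det r_0$, which is de Rham and regular if $w|p$. Choose a component $\mathcal C_w$ through $r_w$ of the lifting ring with this determinant, and with the Hodge and inertial type of $r_w$ if $w|p$.
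\begin{enumerate}
\item For every $n$ there is a finitely ramified lift $r$ of $\bar r_0$, over a finite extension of $\cO$, with $r^c\simeq r^\vee\varepsilon^{-1}$ and $\det r=\det r_0$, such that for $w\in R$ the restriction $r|_{G_{L_{\tilde w}}}$ lies on $\mathcal C_w$ and is congruent modulo $p^n$ to a conjugate of $r_w$.
\item If $r_0$ and $r$ are potentially diagonalizable above $p$, then $r$ is attached to a RACSDC representation.
\end{enumerate}
\end{thm}

Part 1 is \cite[Theorem A]{FKP} for the group $\mathcal G_2$ of \cite{CHT}. The extension of $r_0$ to $\mathcal G_2$ is odd by \cite[Theorem 2.1.1]{BLGGT}, and it supplies the local lifts at the ramified places outside $R$. Part 2 is \cite[Theorem 4.2.1]{BLGGT}.

By Krasner's lemma and weak approximation, we may fix a totally real field $F^+$ with $F^+\otimes\Qp\simeq F\times\Qp$. Let $v$ and $v'$ be the two places above $p$. The real embeddings $\tau$ of $F^+$ are identified with the elements of $\Sigma$ together with one embedding $\tau'$ inducing $v'$.

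Let $\ell\nmid2p$ be a prime, and $\mathfrak q\nmid p$ a place of $F^+$ whose residue field has cardinality $\equiv-1\pmod\ell$. A character $\theta$ of order $\ell$ of the multiplicative group of the quadratic extension of this residue field defines a depth zero supercuspidal representation $\Pi(\theta)$ of $GL_2(F^+_{\mathfrak q})$, up to unramified twist. For $k\geq1$ let $\mathcal D_k$ be the discrete series representation of $GL_2(\R)$ of lowest weight $k+1$.

\begin{prop}\label{hilbert}
Suppose $p\geq p_0$. Let $\theta$ be as above, let $k_\tau\geq1$ be integers, and let $x\in\Qb^\times$ satisfy $|\val(x)|<\sum_{\kappa\in\Sigma}\epsilon_\kappa k_\kappa$. Then there is a cuspidal representation $\Pi$ of $GL_2(\A_{F^+})$ such that, up to local twists:
\begin{enumerate}
\item $\Pi_\tau\simeq\mathcal D_{k_\tau}$ for all $\tau$, and $\Pi_{\mathfrak q}\simeq\Pi(\theta)$;
\item $\Pi_v$ is unramified, and the ratio of its Satake parameters is as close to $x$ as we wish.
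\end{enumerate}
\end{prop}

The $k_\tau$ need not have the same parity, which is why we pass through a CM field.

\begin{proof}
Choose $\alpha_1,\alpha_2$ with $\alpha_1\alpha_2=b$ and $\alpha_1/\alpha_2=x$, and put $a=\alpha_1+\alpha_2$. Then
\[
\val(a)\geq\tfrac12\Bigl(\sum_\kappa k_\kappa-|\val(x)|\Bigr)>\tfrac12\sum_\kappa(1-\epsilon_\kappa)k_\kappa=2N/q .
\]
So Proposition \ref{family} gives $T_a$ and $T_0=\Ind\xi$.

Choose a CM quadratic extension $L/F^+$ split at $v$, $v'$ and $\mathfrak q$. It has a completion equal to $\Qp$, so $[L(\mu_p):L]=p-1$. Choose another one, $M/F^+$, inert at $v$ and $\mathfrak q$ and not contained in $L(\mu_p)$. For any choice of signs there is a unitary Hecke character $\psi$ of $M$ with $\psi_\tau(y)=(y/|y|)^{\pm k_\tau}$, which is unramified at $v$ and equal to $\theta$ on the units at $\mathfrak q$. Indeed, the product of these local characters is trivial on a subgroup of finite index of $\cO_M^\times$. By Chevalley's theorem this subgroup contains a congruence subgroup of level prime to $v\mathfrak q$.

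Let $\Pi_0$ be the automorphic induction of $\psi$. Let $\omega$ be a unitary Hecke character of $L$ extending the inverse of the central character of $\Pi_0$. Then $\omega_\tau(y)=(y/|y|)^{m_\tau}$ with $m_\tau\equiv k_\tau+1\pmod2$, so $\Pi_{0,L}\otimes\omega$ is RACSDC, with central character $\omega/\omega^c$. Its Galois representation is $r_0=\Ind_{G_{ML}}^{G_L}\Psi$, where the quotient of $\Psi$ by its $\mathrm{Gal}(ML/L)$-conjugate is attached to the algebraic character $\psi/\psi^c$. On inertia at $\mathfrak q$ this quotient has order $\ell$, and the same holds modulo $\varpi_E$. As $M\not\subset L(\mu_p)$, the representation $\bar r_0|_{G_{L(\mu_p)}}$ is absolutely irreducible. Being induced, $r_0$ is potentially diagonalizable above $p$.

The Hodge--Tate weights of $\xi$ at the two embeddings of $F_2$ above $\kappa$ differ by $k_\kappa$. Choose the signs so that the crystalline characters $\Psi_v/\Psi_v^c$ and $\xi/\xi^c$ of $G_{F_2}$ have the same weights. They then agree on inertia. Viewed on $F_2^\times=\cO_{F_2}^\times\times\varpi^\Z$, the character $\Psi_v/\xi$ is therefore Galois invariant, so it extends to a de Rham character $\chi$ of $G_F$. Hence $r_0|_{G_F}\simeq T_0\otimes\chi$.

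Apply Theorem \ref{FKP} with $R=\{v,v',\mathfrak q\}$, with $E$ so large that the components are geometrically irreducible. At $v$ take $T_a\otimes\chi$ and the twist of the component of Proposition \ref{family}. At $v'$ take the restriction of $r_0$ and a potentially crystalline component through it. These are components of the potentially semi-stable lifting rings, by the dimension formulas of \cite{Kis}. At $\mathfrak q$ take the restriction of $r_0$ and any component through it. The resulting $r$ is potentially diagonalizable above $p$, so it comes from a RACSDC representation $\Pi'$.

The central character of $\Pi'$ is $\omega/\omega^c$, because $\det r=\det r_0$. So $\Pi'^c\simeq\Pi'^\vee\simeq\Pi'\otimes\omega^c/\omega$, and $\Pi'\otimes\omega^{-1}$ descends to a cuspidal representation $\Pi$ of $GL_2(\A_{F^+})$ by \cite{Lan}. The representations $r$ and $r_0$ have the same Hodge--Tate weights and the same inertial type at $\mathfrak q$, which gives 1. The representation $r|_{G_F}\otimes\chi^{-1}$ is crystalline, so by \cite{Car} $\Pi_v$ is a twist of an unramified representation. The ratio $x'$ of its Satake parameters satisfies
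\[
x'+x'^{-1}+2=\tr(\varphi^f)^2/\det(\varphi^f).
\]
The right hand side is a regular function on the generic fibre of the crystalline lifting ring \cite{Kis}. It tends to $x+x^{-1}+2$ as $n\to\infty$, which gives 2.
\end{proof}

\section{Test functions}\label{S5}

Fix a frame. In this section $J$ and $H$ are intermediate groups with $\hat H=Z_{\hat J}(s)^\circ\neq\hat J$ and $s\in\hat T[2]$. Thus $(H,s)$ is an elliptic endoscopic datum for $J$, with the $L$-embedding given by $\hat H\subset\hat J$. We use Whittaker-normalized transfer factors. Orbital integrals are normalized by the Weyl discriminant, so the factor $\Delta_{IV}$ is omitted. The transfer factor is then equal to $1$ on the split torus $T$.

\subsection{Supercuspidal places}\label{sc}

Choose a prime $\ell\nmid2p$ so large that some $y\in\hat T[\ell]$ has trivial stabilizer in $W$. Let $n\in\hat H_0$ be a lift of $-1\in W$. Let $\mathsf k$ be an absolutely unramified local field whose residue field has cardinality $\equiv-1\pmod\ell$. Sending a generator of tame inertia to $y$ and a Frobenius element to $n$ defines a parameter $\mathfrak f:W_{\mathsf k}\to\hat H_0$. For every intermediate $H$ it is tame, regular semisimple and elliptic in the sense of DeBacker and Reeder \cite{DR}. It therefore defines a non-empty finite set $\Pi_{\mathfrak f}(H)$ of depth zero supercuspidal representations of $H(\mathsf k)$.

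We assume that the residue characteristic of $\mathsf k$ is large in terms of $G$. Then the following hold.
\begin{itemize}
\item The character $S\Theta^H:=\sum_{\sigma\in\Pi_{\mathfrak f}(H)}\Theta_\sigma$ is stable \cite{DR}.
\item Its endoscopic lift to $J(\mathsf k)$ is $\sum_{\pi\in\Pi_{\mathfrak f}(J)}c_\pi\Theta_\pi$ with $c_\pi\neq0$ \cite{Kal}.
\end{itemize}

By a \textit{supercusp form} we mean a finite sum of matrix coefficients of supercuspidal representations. We call a supercusp form $h$ on $H(\mathsf k)$ \textit{good} if
\begin{itemize}
\item its transfer to every proper endoscopic datum of $H$ vanishes, and
\item $\tr\sigma(h)\geq0$ for all irreducible $\sigma$, with strict inequality for $\sigma\in\Pi_{\mathfrak f}(H)$.
\end{itemize}

\begin{lemma}\label{cusp}
\begin{enumerate}
\item Every intermediate group has a good supercusp form.
\item There is a supercusp form $f$ on $J(\mathsf k)$, with $\tr\pi(f)=0$ for all irreducible $\pi\notin\Pi_{\mathfrak f}(J)$, which has a good transfer to $(H,s)$ and transfers to zero on every endoscopic datum not equivalent to $(H,s)$.
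\end{enumerate}
\end{lemma}

\begin{proof}
For a supercuspidal $\sigma$, let $f_\sigma$ be a supercusp form with trace $1$ on $\sigma$ and trace $0$ on all other irreducible representations. Its regular orbital integrals vanish off the elliptic set, and on that set they equal the complex conjugate of the normalized character of $\sigma$. Put $h_0=\sum_{\sigma\in\Pi_{\mathfrak f}(H)}f_\sigma$. By the stability of $S\Theta^H$, the orbital integrals of $h_0$ are constant on stable classes. So all its unstable orbital integrals vanish, and $h_0$ is good.

Put $f=\sum\bar c_\pi f_\pi$. By the character identity, the orbital integral of $f$ at an elliptic $\gamma$ is the conjugate of $\sum_{\gamma_H}\Delta(\gamma_H,\gamma)S\Theta^H(\gamma_H)$. So $f$ is, up to a non-zero scalar, the image of $h_0$ under the adjoint of the transfer map. By \cite[\S\S2--3]{Art96}, transfer identifies the space of orbital integrals of cuspidal functions on $J(\mathsf k)$ with the orthogonal direct sum, over the elliptic endoscopic data, of the spaces of stable cuspidal orbital integrals invariant under the outer automorphisms of the datum. Hence $f$ transfers to zero on the other elliptic data, and after rescaling it transfers on $(H,s)$ to
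\[
h=\sum_{\alpha\in\mathrm{Out}(H,s)}h_0\circ\alpha .
\]
No sign occurs in this sum: the relative transfer factors are invariant under $\alpha$ and $\Delta=1$ on $T$, so $\Delta$ itself is invariant. Each $h_0\circ\alpha$ has non-negative traces and no unstable orbital integrals, so $h$ is good. The transfer of $f$ to a non-elliptic datum vanishes because $f$ is cuspidal.
\end{proof}

The simply connected cover of $H_0$ is $SL_2^r$. Fix $\sigma_0\in\Pi_{\mathfrak f}(H_0)$. It is compactly induced from a Deligne--Lusztig representation. The corresponding character has order $\ell$ on the norm one torus of the $i$-th factor $SL_2$, because $\beta_i(y)\neq1$. So there are characters $\theta_1,\dots,\theta_r$ of order $\ell$ such that $\sigma_0$ and $\boxtimes_i\Pi(\theta_i)$ have a common irreducible constituent as representations of $SL_2(\mathsf k)^r$. We fix these characters.

\subsection{Real places}

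Let $\mu\in\rho+X$ satisfy $|\langle\mu,\beta\rangle|\geq2$ for all coroots $\beta$ of $G$. By Lemma \ref{chain}, for an intermediate $H$ every element of $W\mu$ is the infinitesimal character of an algebraic representation of $H$ with regular highest weight. It is also the infinitesimal character of a unique discrete series $L$-packet of $H(\R)$. By \cite{SR}, an irreducible unitary representation with such an infinitesimal character is cohomologically induced from a character. Regularity of the weight forces the inducing subalgebra to be a Borel subalgebra, so the representation belongs to this packet.

Let $e^H_\mu$ be the average of pseudo-coefficients \cite{CD} of the members of the packet with infinitesimal character $\mu$. For an irreducible unitary $\sigma$, it follows that $\tr\sigma(e^H_\mu)$ is positive if $\sigma$ has infinitesimal character $\mu$, and is zero otherwise.

\begin{lemma}\label{real}
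Let $f$ be a pseudo-coefficient of the generic discrete series representation of $J(\R)$ with infinitesimal character $\mu$. Then $\sum_{w\in W_H\backslash W_J}e^H_{w\mu}$ is a transfer of $f$.
\end{lemma}

\begin{proof}
By Shelstad's character identities \cite{She}, the stable character of a tempered packet of $H(\R)$ lifts to a combination of the characters in the corresponding packet of $J(\R)$, in which the generic member has coefficient $1$. So the stable character of a tempered packet takes the value $1$ on a transfer of $f$ if the packet is discrete with infinitesimal character in $W_J\mu$, and the value $0$ otherwise. These values determine the stable orbital integrals.
\end{proof}

\subsection{Split places}\label{split}

Let $\mathsf k'$ be a non-archimedean local field of characteristic zero, with ring of integers $\mathfrak o$ and uniformizer $\varpi'$. Let $\chi$ be a smooth character of $T(\mathsf k')$, and $x$ a cocharacter of $T$ which is strictly dominant for $J$. Let $\phi_x$ be the function on $T(\mathsf k')$ supported on $x(\varpi')T(\mathfrak o)$ with $\phi_x(x(\varpi')t)=\chi(t)^{-1}$. Its support consists of strongly regular elements of $J$.

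There are functions $f_x$ on $J(\mathsf k')$ and $f_x^H$ on $H(\mathsf k')$, supported on conjugates of the $W_J$-translates of $x(\varpi')T(\mathfrak o)$, whose orbital integrals on $T(\mathsf k')$ both equal $\sum_{w\in W_J}\phi_x\circ w$. Then $f_x^H$ is a transfer of $f_x$. The transfer of $f_x$ to a non-split endoscopic group vanishes, since such a group has no split maximal torus.

Write $r_B$ for the normalized Jacquet module with respect to the Borel subgroup, and $[r_B\pi:\chi']$ for the multiplicity of a character $\chi'$ in it. Give $T(\mathfrak o)$ volume one. The Weyl integration formula and Casselman's theorem \cite{Cas} give
\begin{align}
\tr\pi(f_x)&=\sum_{\chi'}[r_B\pi:\chi']\;\chi'(x(\varpi')),\label{trJ}\\
\tr\sigma(f^H_x)&=\sum_{\chi'}\Bigl(\sum_{w}[r_B\sigma:w\chi']\Bigr)\chi'(x(\varpi')).\label{trH}
\end{align}
Here $\chi'$ runs over the characters that agree with $\chi$ on $T(\mathfrak o)$. The element $w$ runs over the elements of $W_J$ that carry the dominant chamber of $J$ into that of $H$, and these include $w=1$. The representations that contribute lie in finitely many Bernstein components, independently of $x$.

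\section{Endoscopic transfer}\label{S6}

We keep the frame and the data of section \ref{sc}. Let $\tF$ be a totally real field of even degree, with ring of ad\`eles $\A$ and a place $v$ such that $\tF_v=F$. Let $S_0\not\ni v$ be a set of at least two places with completion $\mathsf k$. For each real place $\tau$ fix $\mu_\tau\in\rho+X$ with $|\langle\mu_\tau,\beta\rangle|\geq2$ for all coroots $\beta$ of $G$.

\begin{definition}\label{defA}
For an intermediate group $H$ and $\zeta\in\hat T(\Qb)$, let $\mathcal A(H,\zeta)$ be the set of cuspidal automorphic representations $\sigma$ of $H(\A)$ such that:
\begin{enumerate}
\item[(a)] $\sigma_\tau$ has infinitesimal character $\mu_\tau$ for every real $\tau$;
\item[(b)] $\sigma_w\in\Pi_{\mathfrak f}(H)$ for $w\in S_0$;
\item[(c)] $r_B\sigma_w\neq0$ for every finite $w\notin S_0$;
\item[(d)] $\sigma_v$ is a subquotient of the principal series $I_H(\zeta)$.
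\end{enumerate}
\end{definition}

\begin{prop}\label{base}
Suppose that $\beta_i(\zeta)\notin\{\pm1,q^{\pm1}\}$ for all $i$. Let $\Pi_1,\dots,\Pi_r$ be cuspidal representations of $GL_2(\A)$ such that, up to local twists, $\Pi_i$ is
\begin{itemize}
\item $\mathcal D_{|\langle\mu_\tau,\beta_i\rangle|}$ at each real $\tau$, and $\Pi(\theta_i)$ at each place of $S_0$;
\item unramified at $v$, with Satake parameters of ratio $\beta_i(\zeta)$;
\item Iwahori-spherical at all other finite places.
\end{itemize}
Then $\mathcal A(H_0,\zeta)\neq\emptyset$.
\end{prop}

\begin{proof}
Let $\iota:\tilde H=SL_2^r\to H_0$ be the covering, with kernel $C\simeq\{\pm1\}^m$. Restricting the forms in $\boxtimes_i\Pi_i$ gives a cuspidal representation $\tilde\sigma$ of $\tilde H(\A)$. The local constituents of the restriction are permuted transitively by $GL_2^r$. By weak approximation we may therefore conjugate by $GL_2(\tF)^r$ so that $\tilde\sigma_w$ occurs in $\sigma_0$ for all $w\in S_0$. The component $\tilde\sigma_v$ is the pullback of $I_{H_0}(\zeta)$, which is irreducible by the hypothesis on $\zeta$.

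The group $C$ acts trivially on every $\tilde\sigma_w$. At $w\in S_0$ this holds because $\tilde\sigma_w$ occurs in $\sigma_0$. At the other finite places there is an Iwahori-fixed vector. At a real place the central character is that of the weight $\mu_\tau-\rho_{H_0}$, which lies in $X$ by Lemma \ref{chain}.

We extend $\tilde\sigma$ to $H_0$, as in \cite{LS}. The group $A=\iota(\tilde H(\A))$ is the kernel of a map $H_0(\A)\to(\A^\times/\A^{\times2})^m$, and $\tF^\times/\tF^{\times2}$ embeds discretely in $\A^\times/\A^{\times2}$. So $H_0(\tF)\cap A=\iota(\tilde H(\tF))$, and $A$ is open in $H_0(\tF)A$. A form in $\tilde\sigma$ is thus a function on $H_0(\tF)\backslash H_0(\tF)A$. For a small compact open $U\subset H_0(\A^\infty)$ it extends to a $U$-invariant function on the open subgroup $H_0(\tF)AU$, and then by zero to a cusp form on $H_0(\A)$. Decomposing this cusp form, we find a cuspidal $\sigma$ such that $\sigma_w$ contains $\tilde\sigma_w$ for all $w$. It satisfies (a) and (c).

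Two irreducible representations of $H_0(\tF_w)$ with a common constituent on $\tilde H(\tF_w)$ differ by a character of the quotient $(\tF_w^\times/\tF_w^{\times2})^m$. Quadratic Hecke characters with prescribed components at $S_0\cup\{v\}$ exist. So a twist of $\sigma$ also satisfies (b) and (d).
\end{proof}

We now recall the form of the trace formula that we use. Let $J'$ be a connected semisimple group over $\tF$. Let $f=\prod f_w$ be a test function which is a supercusp form at the places of $S_0$ and is supported on strongly regular elements at $v$. Put
\[
I^{J'}(f):=\sum_{\pi\text{ cuspidal}}m(\pi)\tr\pi(f).
\]
By the simple trace formula \cite[\S7]{Art88}, $I^{J'}(f)$ is the sum of the strongly regular elliptic terms of the geometric side. These terms are stabilized in \cite[\S6.4]{KS}, given the transfer and the fundamental lemma \cite{Wal}, \cite{Ngo}:
\begin{equation}\label{stab}
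I^{J'}(f)=\sum_{H'}\iota(J',H')\,ST^{H'}(f^{H'}),\qquad\iota(J',H')>0 .
\end{equation}
Here $H'$ runs over the elliptic endoscopic data, and $ST^{H'}$ is a sum of stable orbital integrals. If $f_w$ is the unit of a hyperspecial Hecke algebra, only data unramified at $w$ contribute \cite[\S7]{Kot}.

\begin{prop}\label{up}
Let $J$ and $H$ be as in section \ref{S5}. If $\mathcal A(H,\zeta)\neq\emptyset$, then $\mathcal A(J,\zeta)\neq\emptyset$.
\end{prop}

\begin{proof}
Let $\sigma\in\mathcal A(H,\zeta)$. Choose a finite set $S\ni v$ of finite places, disjoint from $S_0$, so large that $\sigma$ is spherical and the fundamental lemma holds outside $S\cup S_0$. There are finitely many Galois extensions of $\tF$ of degree at most $|W|$ which are unramified at the finite places outside $S_0$. Enlarge $S$ so that no non-trivial one splits completely at all places of $S$. For $w\in S$ choose a character $\chi_w$ occurring in $r_B\sigma_w$, and put $\chi_S=\prod\chi_w$. By (d), $\chi_v\in W_H\zeta$.

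Let $x=(x_w)_{w\in S}$ be a tuple of cocharacters that are strictly dominant for $J$. Define $f$ on $J(\A)$ as follows. At the real places use Lemma \ref{real}, at $S_0$ use Lemma \ref{cusp}, at $w\in S$ use the function $f_{x_w}$ attached to $\chi_w$, and elsewhere use the unit element. Let $f^H$ be the product of the transfers described there.

Suppose that $H'$ contributes to \eqref{stab}. It is unramified outside $S\cup S_0$ and split at every place of $S$. Its splitting field has degree at most $|W|$, so $H'$ is split by the choice of $S$. A split datum is determined, over $\tF$ as over $\mathsf k$, by a semisimple conjugacy class in $\hat J/Z(\hat J)$. Lemma \ref{cusp} now shows that $H'$ is equivalent to $(H,s)$. Next apply \eqref{stab} to $H$ and $f^H$. Since $f^H$ is good at $S_0$, only $H$ itself contributes. Therefore
\begin{equation}\label{compare}
I^J(f)=c\,I^H(f^H),
\end{equation}
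with $c\neq0$ independent of $x$.

On either side, the representations that contribute have infinitesimal character in a fixed finite set and bounded level. So they are finite in number, independently of $x$. By \eqref{trJ} and \eqref{trH}, both sides are finite linear combinations of the functions $x\mapsto\prod_w\chi'_w(x_w(\varpi_w))$, where $\chi'$ agrees with $\chi_S$ on $\prod_{w\in S}T(\cO_w)$. These functions are distinct characters of the semigroup of tuples $x$, because that semigroup generates $X_*(T)^S$. So they are linearly independent.

At every place outside $S$, the function $f^H$ has non-negative trace on every irreducible unitary representation, and positive trace on the component of $\sigma$. The multiplicities in \eqref{trH} are non-negative. So the coefficient of $\chi_S$ in $I^H(f^H)$ is a sum of non-negative terms, and the term of $\sigma$ is positive.

By \eqref{compare}, the coefficient of $\chi_S$ in $I^J(f)$ is non-zero. So there is a cuspidal $\pi$ such that $\chi_w$ occurs in $r_B\pi_w$ for $w\in S$, and $\tr\pi_w(f_w)\neq0$ for $w\notin S$. Such a $\pi$ satisfies (a)--(d).
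\end{proof}

\begin{prop}\label{compact}
If $\mathcal A(G,\zeta)\neq\emptyset$, then there is a form $G'$ of $G$ over $\tF$, compact at infinity and split at all finite places, with an automorphic representation $\pi$ satisfying (a) and (d).
\end{prop}

\begin{proof}
Since $-1\in W$, the compact real form of $G$ is an inner form, and the fundamental group of $G_{\rm ad}$ is killed by $2$. The number of real places is even, so $G'$ exists by \cite[Proposition 2.6]{Kot}.

Let $\sigma\in\mathcal A(G,\zeta)$, and choose $S$ and $\chi_S$ as in the previous proof. Let $f^\infty$ be a good supercusp form at $S_0$, the function $f_{x_w}$ at $w\in S$, and the unit element elsewhere. Put $f=f^\infty\prod_\tau e^G_{\mu_\tau}$ on $G(\A)$. Put $f'=f^\infty\prod_\tau f'_\tau$ on $G'(\A)$, where $f'_\tau$ is the conjugate of the character of the irreducible representation with infinitesimal character $\mu_\tau$. By the character identities for inner forms \cite{She}, $f'_\tau$ transfers to a non-zero multiple of $e^G_{\mu_\tau}$.

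For both $f$ and $f'$ only the datum $G$ contributes to \eqref{stab}. So $I^{G'}(f')=c\,I^G(f)$ with $c\neq0$ independent of $x$. As before, the coefficient of $\chi_S$ in $I^G(f)$ is positive. Any $\pi$ contributing to this coefficient in $I^{G'}(f')$ has the required properties.
\end{proof}

\section{Points of the Hodge polytope}\label{S7}

\begin{proof}[Proof of Theorem \ref{dense}]
Fix a frame and elements $w_\kappa$ satisfying \eqref{box} for $\nu(\zeta)$. There is a dense Zariski open subset of $\hat T$ on which the principal series of $G(F)$ is irreducible and no $\beta_i$ takes a value in $\{\pm1,q^{\pm1}\}$. The map $\nu$ is locally constant. So it is enough to treat $\zeta$ in this subset.

Let $F^+$ be as in section \ref{S4}, and $\ell$ as in section \ref{sc}. Apply the Chebotarev theorem to complex conjugation in $F^+(\mu_\ell)/F^+$. It gives a place $\mathfrak q\nmid p$ such that $\mathsf k=F^+_{\mathfrak q}$ satisfies the assumptions of section \ref{sc}. We obtain characters $\theta_1,\dots,\theta_r$.

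Put $\mu_\tau=w_\kappa\mu_\kappa$ if $\tau$ corresponds to $\kappa\in\Sigma$, and $\mu_{\tau'}=3\rho$. Since $V$ is regular, $|\langle\mu_\tau,\beta\rangle|\geq2$ for every coroot $\beta$. For each $i$, apply Proposition \ref{hilbert} with
\[
\theta=\theta_i,\qquad k_\tau=|\langle\mu_\tau,\beta_i\rangle|,\qquad x=\beta_i(\zeta).
\]
Its hypothesis is exactly \eqref{box}. We get cuspidal representations $\Pi_i$ whose Satake ratios $x_i$ at $v$ are as close to $\beta_i(\zeta)$ as we wish. The map $(\beta_i)_i:\hat T\to\mathbb G_m^r$ is an isogeny, so there is $\zeta'$ close to $\zeta$ with $\beta_i(\zeta')=x_i$. We may assume that $\zeta'$ lies in the open subset above.

By \cite[Lemma 4.1.2]{CHT} there is a totally real solvable extension $\tF/F^+$ of even degree, totally split at $v$ and $\mathfrak q$, over which every $\Pi_i$ becomes Iwahori-spherical at all finite places not above $v$ or $\mathfrak q$. The base changes \cite{Lan} are cuspidal, being supercuspidal above $\mathfrak q$. Let $S_0$ be the set of places above $\mathfrak q$. Choose a place above $v$, and attach to each real place of $\tF$ the weight $\mu_\tau$ of its restriction to $F^+$.

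Proposition \ref{base} gives $\mathcal A(H_0,\zeta')\neq\emptyset$. Applying Proposition \ref{up} along the chain of Lemma \ref{chain} gives $\mathcal A(G,\zeta')\neq\emptyset$. The representation of the compact form with infinitesimal character $w_\kappa\mu_\kappa$ is $V_{\lambda_\kappa}$, and $I(\zeta')$ is irreducible. So $(\zeta',V)$ is automorphic by Proposition \ref{compact}. The last assertion follows from Lemma \ref{aut} by taking the closure of the image.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By Theorem \ref{dense} and Lemma \ref{irr}, $\zeta$ is a limit of points $\zeta_n$ such that $\mathcal U(\zeta_n,V)$ has an invariant norm. Lemma \ref{closed} gives the first assertion, and Lemma \ref{irr} the second.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
In each case we show that $\nu=\nu(\zeta)$ lies in $\mathcal N(V)$. Fix a frame consisting of positive roots of $\hat G$.

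\textbf{(1)}. Take $w_\kappa=1$ for all $\kappa$ and use \eqref{eps}.

\textbf{(2)}. Let $\mu$ be the common value of the $\mu_\kappa$. By Carath\'eodory's theorem $\nu=\sum_{j=0}^rt_jy_j$, with $y_j\in W\mu$, $t_j\geq0$ and $\sum t_j=\vartheta d$. By \eqref{eps} we have $\sum_\kappa\epsilon_\kappa>\vartheta d+r$. For $j=1,\dots,r$ in turn, put unused embeddings into a set $\Sigma_j$ until $\sum_{\kappa\in\Sigma_j}\epsilon_\kappa>t_j$. Each sum exceeds $t_j$ by less than $1$. So the process can be completed, and the set $\Sigma_0$ of remaining embeddings satisfies $\sum_{\kappa\in\Sigma_0}\epsilon_\kappa>t_0$. Choose $w_\kappa$ with $w_\kappa\mu=y_j$ for $\kappa\in\Sigma_j$. No $\langle y_j,\beta_i\rangle$ vanishes, so
\[
\sum_\kappa\epsilon_\kappa|\langle w_\kappa\mu,\beta_i\rangle|>\sum_jt_j|\langle y_j,\beta_i\rangle|\geq|\langle\nu,\beta_i\rangle| .
\]

\textbf{(3)}. Rescale the linear forms $\beta_i$ to orthonormal coordinates $y\mapsto y_i$ on $X_\R$. Put $m=\max_\kappa|\mu_\kappa|$ and $c=r+4e/(p-1)$. Let $\nu'$ be obtained from $\nu$ by moving each coordinate away from $0$ by $cm$. By hypothesis $\nu'\in\mathcal P(V)$. The polytope $\mathcal P(V)$ is the Minkowski sum of the convex hulls of the orbits $W\mu_\kappa$. By the Shapley--Folkman lemma, $\nu'=\sum_\kappa x_\kappa$, where $x_\kappa$ lies in the convex hull of $W\mu_\kappa$, and lies in $W\mu_\kappa$ itself for all but at most $r$ values of $\kappa$. Choose $w_\kappa$ with $w_\kappa\mu_\kappa=x_\kappa$ when this is possible, and arbitrarily otherwise. Then $\sum_\kappa|(w_\kappa\mu_\kappa)_i|\geq|\nu'_i|-rm$, and \eqref{eps} gives
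\[
\sum_\kappa\epsilon_\kappa|(w_\kappa\mu_\kappa)_i|>|\nu'_i|-rm-\frac{4em}{p-1}=|\nu_i| .\qedhere
\]
\end{proof}

\noindent\textbf{Remark.} The $\epsilon_\kappa$ come only from Proposition \ref{family}. Even if they could be replaced by $1$, the boxes would not fill $\mathcal P(V)$ in general. The remaining Newton points do not come from crystalline parameters with values in a subgroup of type $A_1^r$, so they require a different source of automorphic forms.

\addcontentsline{toc}{section}{References}
\begin{thebibliography}{BLGGT}

\bibitem[Art88]{Art88} J.~Arthur. The invariant trace formula II. Global theory. \emph{J. Amer. Math. Soc.} 1 (1988).

\bibitem[Art96]{Art96} J.~Arthur. On local character relations. \emph{Selecta Math.} 2 (1996).

\bibitem[BB]{BB} L.~Berger and C.~Breuil. Sur quelques repr\'esentations potentiellement cristallines de $GL_2(\Qp)$. \emph{Ast\'erisque} 330 (2010).

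\bibitem[BL]{BL} J.~Bergdall and B.~Levin. Reductions of some two-dimensional crystalline representations via Kisin modules. arXiv:1908.09036.

\bibitem[BLGGT]{BLGGT} T.~Barnet-Lamb, T.~Gee, D.~Geraghty and R.~Taylor. Potential automorphy and change of weight. \emph{Ann. of Math.} 179 (2014).

\bibitem[BLZ]{BLZ} L.~Berger, H.~Li and H.~J.~Zhu. Construction of some families of 2-dimensional crystalline representations. \emph{Math. Ann.} 329 (2004).

\bibitem[BS]{BS} C.~Breuil and P.~Schneider. First steps towards $p$-adic Langlands functoriality. \emph{J. Reine Angew. Math.} 610 (2007).

\bibitem[Car]{Car} A.~Caraiani. Monodromy and local-global compatibility for $l=p$. \emph{Algebra Number Theory} 8 (2014).

\bibitem[Cas]{Cas} W.~Casselman. Characters and Jacquet modules. \emph{Math. Ann.} 230 (1977).

\bibitem[CD]{CD} L.~Clozel and P.~Delorme. Le th\'eor\`eme de Paley--Wiener invariant pour les groupes de Lie r\'eductifs II. \emph{Ann. Sci. \'Ecole Norm. Sup.} 23 (1990).

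\bibitem[CEG+]{CEG} A.~Caraiani, M.~Emerton, T.~Gee, D.~Geraghty, V.~Pa\v{s}k\={u}nas and S.~W.~Shin. Patching and the $p$-adic local Langlands correspondence. \emph{Camb. J. Math.} 4 (2016).

\bibitem[CF]{CF} P.~Colmez and J.-M.~Fontaine. Construction des repr\'esentations $p$-adiques semi-stables. \emph{Invent. Math.} 140 (2000).

\bibitem[CHT]{CHT} L.~Clozel, M.~Harris and R.~Taylor. Automorphy for some $l$-adic lifts of automorphic mod $l$ Galois representations. \emph{Publ. Math. IH\'ES} 108 (2008).

\bibitem[Dal]{Dal} R.~Dalal. Sato--Tate equidistribution for families of automorphic representations through the stable trace formula. arXiv:1910.10800.

\bibitem[Dou]{Dou} G.~Dousmanis. On reductions of families of crystalline Galois representations. \emph{Doc. Math.} 15 (2010).

\bibitem[DR]{DR} S.~DeBacker and M.~Reeder. Depth-zero supercuspidal $L$-packets and their stability. \emph{Ann. of Math.} 169 (2009).

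\bibitem[Fer]{Fer} A.~Ferrari. Th\'eor\`eme de l'indice et formule des traces. \emph{Manuscripta Math.} 124 (2007).

\bibitem[FKP]{FKP} N.~Fakhruddin, C.~Khare and S.~Patrikis. Relative deformation theory, relative Selmer groups, and lifting irreducible Galois representations. \emph{Duke Math. J.} 170 (2021).

\bibitem[GK]{GK} E.~Gro\ss e-Kl\"onne. On the universal module of $p$-adic spherical Hecke algebras. \emph{Amer. J. Math.} 136 (2014).

\bibitem[Kal]{Kal} T.~Kaletha. Endoscopic character identities for depth-zero supercuspidal $L$-packets. \emph{Duke Math. J.} 158 (2011).

\bibitem[Kis]{Kis} M.~Kisin. Potentially semi-stable deformation rings. \emph{J. Amer. Math. Soc.} 21 (2008).

\bibitem[Kot]{Kot} R.~Kottwitz. Stable trace formula: elliptic singular terms. \emph{Math. Ann.} 275 (1986).

\bibitem[KS]{KS} R.~Kottwitz and D.~Shelstad. Foundations of twisted endoscopy. \emph{Ast\'erisque} 255 (1999).

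\bibitem[Lab]{Lab} J.-P.~Labesse. Cohomologie, stabilisation et changement de base. \emph{Ast\'erisque} 257 (1999).

\bibitem[Lan]{Lan} R.~P.~Langlands. \emph{Base change for $GL(2)$}. Ann. of Math. Studies 96, 1980.

\bibitem[LS]{LS} J.-P.~Labesse and J.~Schwermer. Central morphisms and cuspidal automorphic representations. \emph{J. Number Theory} 205 (2019).

\bibitem[Ng\^o]{Ngo} B.~C.~Ng\^o. Le lemme fondamental pour les alg\`ebres de Lie. \emph{Publ. Math. IH\'ES} 111 (2010).

\bibitem[Pra]{Pra} D.~Prasad. Locally algebraic representations of $p$-adic groups. Appendix to P.~Schneider and J.~Teitelbaum, $U(\mathfrak g)$-finite locally analytic representations. \emph{Represent. Theory} 5 (2001).

\bibitem[Pyv]{Pyv} A.~Pyvovarov. On the Breuil--Schneider conjecture: Generic case. arXiv:1803.01610.

\bibitem[She]{She} D.~Shelstad. Tempered endoscopy for real groups III: inversion of transfer and $L$-packet structure. \emph{Represent. Theory} 12 (2008).

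\bibitem[Sor]{Sor} C.~Sorensen. A proof of the Breuil--Schneider conjecture in the indecomposable case. \emph{Ann. of Math.} 177 (2013).

\bibitem[SR]{SR} S.~Salamanca-Riba. On the unitary dual of real reductive Lie groups and the $A_{\mathfrak q}(\lambda)$ modules: the strongly regular case. \emph{Duke Math. J.} 96 (1999).

\bibitem[ST]{ST} P.~Schneider and J.~Teitelbaum. Banach--Hecke algebras and $p$-adic Galois representations. \emph{Doc. Math.}, Extra Volume (2006).

\bibitem[Wal]{Wal} J.-L.~Waldspurger. Le lemme fondamental implique le transfert. \emph{Compositio Math.} 105 (1997); Endoscopie et changement de caract\'eristique. \emph{J. Inst. Math. Jussieu} 5 (2006).

\end{thebibliography}

\end{document}
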